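\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{vtheorem}{Theorem}
\newtheorem{vcorollary}[vtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\op}{{\rm op}}
\newcommand{\id}{{\rm id}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\fin}{$\:\bullet$\medskip}

\begin{document}

\title{On hyperfinite subfactors which are not weakly amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every integer $n\geq5$ we construct an irreducible inclusion $N\subset M$ of hyperfinite ${\rm II}_1$ factors with index $n$ and principal graph $A_\infty$ such that no extension of the conditional expectation $E:M\to N$ to atomic W*-algebras has an invariant hypertrace. This disproves S.~Popa's conjecture that all hyperfinite $A_\infty$-subfactors are weakly amenable, which was proposed as a route to V.~F.~R.~Jones' problem on the index values of irreducible hyperfinite subfactors. Among integers the bound $n\geq5$ is optimal. Moreover, the identity of $M$ cannot be approximated by completely positive maps of finite rank which preserve $N$, and the inclusion has no non-trivial central sequences. The construction is a substitute for the Bernoulli shift for the duals of the quantum permutation groups.
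\end{abstract}

\noindent
{\it Primary Classification:} 46L37 \newline
{\it Secondary Classification:} 46L10, 46L67.

\bigskip\noindent
Throughout, $\tau$ denotes a normalized trace and $R$ the hyperfinite ${\rm II}_1$ factor. For an inclusion $N\subset M$ of ${\rm II}_1$ factors of finite index, $E:M\to N$ is the trace preserving conditional expectation. The mapping $[M:N]\cdot E-\id_M$ is completely positive \cite{PP,FK}. We call $N\subset M$ an {\it $A_\infty$-subfactor} if $[M:N]\geq4$ and its higher relative commutants are generated by the Jones projections. Such a subfactor is irreducible.

A basic method of index theory is to extend a conditional expectation to atomic W*-algebras, where it is described by a bipartite graph. M.~Frank and E.~Kirchberg \cite{FK} used it to compare the definitions of finite index for C*-algebras. S.~Popa \cite{Po94,Po23} developed it into a representation theory of subfactors. A {\it W*-representation} of $N\subset M$ is a non-degenerate commuting square embedding into an inclusion ${\cal N}\subset{\cal M}$ of atomic W*-algebras with a conditional expectation ${\cal E}$. A {\it hypertrace} for it is a state $\varphi=\varphi\circ{\cal E}$ on ${\cal M}$ with $M$ in its centralizer. The subfactor is {\it weakly amenable} if some W*-representation with an ${\cal E}$-invariant semifinite trace has a hypertrace.

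The problem behind this notion is Problem 1 of \cite{Jo83}: which numbers are indices of irreducible subfactors of $R$? Popa proved that the index of a weakly amenable irreducible subfactor is the squared norm of a bipartite graph \cite[Th.~1.1]{Po23}. In the introduction of \cite{Po23} he conjectured that every hyperfinite $A_\infty$-subfactor is weakly amenable, and more precisely that it has a hypertrace on a specific universal W*-representation (``ufc-amenability''). As he explains there, this would confine the indices of all irreducible hyperfinite subfactors to the set of squared graph norms.

The examples of hyperfinite $A_\infty$-subfactors in \cite{Sch,BC} come from commuting squares of type I algebras, as do those recently found by K.~Kitamura \cite{Kit} for every integer index $n\geq4$. On the other hand, N.~Ozawa and S.~Popa \cite{OP} showed that Bernoulli shifts of non-amenable groups are not weakly compact, and this is an obstruction to hypertraces. But a subfactor built from a group action retains the group in its higher relative commutants, and the Bernoulli shift has no direct analogue for quantum groups, cf.~\cite{Kit}.

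Here is a typical example. Let $\Gamma=\langle a,b:a^2=b^3=1\rangle$ act on $R$ by a Bernoulli shift $\sigma$. The homomorphism
\[
x\mapsto{\rm diag}\big(x,\sigma_a(x)\big)\oplus{\rm diag}\big(x,\sigma_b(x),\sigma_b^2(x)\big)\in M_5(R)
\]
describes the inclusion $R\subset(R\rtimes\Z_2)\oplus(R\rtimes\Z_3)$ of index $5$. It has the spectral gap we want, but it preserves the decomposition $\C^5=\C^2\oplus\C^3$. Our observation is that this homomorphism is implemented by an infinite product of unitaries, one for each level of a tree, and that the subspaces $\C^2$ and $\C^3$ may be moved from level to level. The index survives as long as {\it consecutive} subspaces are orthogonal. The group disappears, and the spectral gap remains.

Call a normal state $\omega$ on $M\bar\otimes M^\op$ {\it compatible} if
\[
\omega(x\otimes y^\op)=\omega(E(x)\otimes y^\op)\qquad(x\in M,\ y\in N).
\]

\begin{vtheorem}\label{main}
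For every integer $n\geq5$ there exist a hyperfinite $A_\infty$-subfactor $N\subset M$ of index $n$ and projections $p_1,\dots,p_n\in M$ with sum $1$ such that
\begin{equation}\label{ineq}
|\omega(u\otimes(u^*)^\op)|\;\leq\;12\,n\,\Big(1-\sum_{i=1}^n\omega(p_i\otimes p_i^\op)\Big)^{1/8}
\end{equation}
for every compatible normal state $\omega$ and every unitary $u\in N$ with $\tau(u)=0$.
\end{vtheorem}

\noindent
The functional $x\otimes y^\op\mapsto\tau(xy)$ is a pointwise limit of normal states because $M$ is hyperfinite. By (\ref{ineq}) these states cannot be chosen compatible.

\begin{vcorollary}\label{cor}
Let $N\subset M$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] Let ${\cal M}$ be an atomic W*-algebra containing $M$ as a unital W*-subalgebra, and let ${\cal E}:{\cal M}\to{\cal N}$ be a faithful normal conditional expectation extending $E$. Then no ${\cal E}$-invariant state on ${\cal M}$ has $M$ in its centralizer. In particular, $N\subset M$ is neither weakly amenable nor ufc-amenable.
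\item[(ii)] No net of normal completely positive maps $\Phi:M\to M$ of finite rank with $\Phi(N)\subset N$ converges pointwise $\sigma$-weakly to $\id_M$. In particular, $N\subset M$ is not approximated by finite-dimensional commuting squares, not even by degenerate ones.
\end{itemize}
\end{vcorollary}

\noindent
The theorem does not solve Jones' problem. It refutes the general principle from which the restrictions on the index were expected to follow. The restrictions themselves, and weak amenability of hyperfinite $A_\infty$-subfactors with index in $(4,5)$, are not decided here.

\medskip\noindent
{\it Plan of the proof:}\newline
In section one we define $N$ as the image of a limit of inner homomorphisms $R\to M_n(R)$ given by magic unitaries. Infinite products of quantum group representations are a familiar source of actions \cite{Va,Kit}. In the usual product type actions the entries of different factors commute. Here the entries of consecutive factors do not, and this is what produces the spectral gap.

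In section two we identify the higher relative commutants. Along long stretches of the tree our homomorphism looks like the example above. This forces an intertwiner to be a scalar tensor fixed by many copies of the dual of $\Gamma$, and known generation theorems for quantum permutation groups \cite{Ba21,BCF} then apply.

In section three we show that commuting an element of $R$ past the $p_i$ moves its support away from the root more often than towards it. The Pimsner--Popa inequality and operator monotonicity of the square root turn this into (\ref{ineq}). The use of a spectral gap follows the group case \cite{Jo83b,OP}. The last section records some consequences.

\section{The construction}

Fix $n\geq5$. A {\it pair} or {\it triple} is a subset of $\{1,\dots,n\}$ with two or three elements. We choose a sequence $S_1,S_2,\dots$ of pairs and triples with the following properties.
\begin{itemize}
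\item[(S1)] $S_m\cap S_{m+1}=\emptyset$ for all $m$.
\item[(S2)] Among any three consecutive terms there is a triple.
\item[(S3)] For every $k$ some finite block occurs infinitely often in the sequence and contains, for every pair $A$ and every triple $B$ disjoint from $A$, a run $A,B,A,B,\dots$ of length at least $3k+1$.
\end{itemize}
Such a sequence exists. Since $n\geq5$, the graph on the set of pairs in which disjoint pairs are adjacent is connected. So we can list all disjoint couples $(A,B)$, with repetitions, as $(A_1,B_1),\dots,(A_r,B_r)$ in such a way that $A_i\cap A_{i+1}=\emptyset$, indices being taken modulo $r$. Let $\beta_k$ be the block
\[
(A_1B_1)^{2k}A_1\,(A_2B_2)^{2k}A_2\cdots(A_rB_r)^{2k}A_r ,
\]
and take the sequence $\beta_1\,\beta_1\beta_2\,\beta_1\beta_2\beta_3\cdots$.

Put $d_m=|S_m|$. Let $T$ be the rooted tree with levels
\[
T_0=\{\emptyset\},\qquad T_m=\{(j_1,\dots,j_m):1\leq j_l\leq d_l-1\}.
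\]
By (S2), $|T_m|\to\infty$. Set
\[
R=\overline{\bigotimes_{v\in T}}\,(M_2(\C),\tau),\qquad R_m=\bigotimes_{v\in T_0\cup\dots\cup T_m}M_2(\C),\qquad R_{-1}=\C .
\]
We identify a finitely supported permutation of $T$ with the unitary of $R$ which permutes the tensor factors $\C^2$ accordingly. Let $s_m$ be the product of the disjoint $d_m$-cycles
\[
v\to(v,1)\to\dots\to(v,d_m-1)\to v\qquad(v\in T_{m-1}).
\]
Then $s_m\in R_m$, $s_m^{d_m}=1$, and $s_m$ commutes with $R_{m-2}$.

A matrix over a C*-algebra is a {\it magic unitary} if its entries are projections and all its rows and columns sum to $1$. Write $d=d_m$, $z=e^{2\pi i/d}$ and $S_m=\{i_0<\dots<i_{d-1}\}$, and let $s_m=\sum_{t\in\Z_d}z^tq_t$ be the spectral decomposition. Let $G_m\in M_n(R)$ be the magic unitary with $(G_m)_{i_a,i_b}=q_{a-b}$ which agrees with the identity matrix outside $S_m\times S_m$. Fourier transformation gives
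\begin{equation}\label{gate}
G_m=1+\sum_{j=1}^{d_m-1}Q_{m,j}\otimes(s_m^j-1),
\end{equation}
where $Q_{m,j}\in M_n(\C)$ is the projection onto the vector $\sum_az^{-ja}e_{i_a}$. These projections are mutually orthogonal, are supported on the coordinates in $S_m$, and depend only on $S_m$ and $j$.

Put $U_m=G_1G_2\cdots G_m$, with the conventions $G_0=U_0=U_{-1}=1$ and $S_0=\emptyset$.

\begin{lemma}\label{magic}
Each $U_m$ is a magic unitary over $R_m$. For $m\geq1$ and $b\in S_m$, the $b$-th column of $U_{m-1}$ has entries in $R_{m-2}$, so they commute with $s_m$.
\end{lemma}

\pf If $b\in S_m$, then $b\notin S_{m-1}$, so $U_{m-1}$ and $U_{m-2}$ have the same $b$-th column. This is the second assertion.

Suppose that $U_{m-1}$ is magic. The columns of $U_m$ outside $S_m$ are those of $U_{m-1}$. For $l\in S_m$,
\[
(U_m)_{il}=\sum_{b\in S_m}(U_{m-1})_{ib}(G_m)_{bl}.
\]
Each summand is a product of two commuting projections, and the summands are mutually orthogonal. So $(U_m)_{il}$ is a projection. Row and column sums equal to $1$ are preserved under matrix multiplication. \fin

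For $l>m$ the unitary $G_l$ commutes with $1\otimes R_{m-1}$. Hence
\begin{equation}\label{alpha}
\alpha(x)=U_m(1\otimes x)U_m^*\qquad(x\in R_{m-1})
\end{equation}
is well defined on $\bigcup_mR_m$. It preserves the trace and extends to a normal embedding $\alpha:R\to M_n(R)$. Its entries are
\[
\alpha_{ij}(x)=\sum_lu_{il}\,x\,u_{jl}\qquad(x\in R_{m-1},\ U_m=(u_{ij})),
\]
and $\alpha_{ij}(R_{m-1})\subset R_m$. Define
\[
N=\alpha(R),\qquad p_i=e_{ii}\otimes1,\qquad M=(N\cup\{p_1,\dots,p_n\})''\subset M_n(R).
\]

\begin{proposition}\label{basis}
For $x\in R$ we have
\begin{equation}\label{comm}
\alpha(x)\,p_j=\sum_ip_i\,\alpha(\alpha_{ij}(x)).
\end{equation}
The trace preserving expectation $E:M\to N$ satisfies $E(p_i)=1/n$, and $\{\sqrt n\,p_i\}_{i=1}^n$ is an orthonormal basis of $M$ over $N$.
\end{proposition}

\pf By normality it suffices to take $x\in R_{m-2}$. Put $U=U_m=(u_{ij})$. Then $U^*p_iU={\rm diag}_l(u_{il})$. After conjugation by $U^*$, equation (\ref{comm}) reads $xu_{jl}=\sum_iu_{il}\alpha_{ij}(x)$ for all $l$. Indeed,
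\[
\sum_{i,l'}u_{il}u_{il'}\,x\,u_{jl'}=\sum_iu_{il}\,x\,u_{jl}=xu_{jl}.
\]
Furthermore, $\tau(p_i\alpha(x))=\frac1n\sum_l\tau(u_{il}x)=\frac1n\tau(x)$, so $E(p_i)=1/n$. By (\ref{comm}) the space $\sum_ip_iN$ is a $*$-algebra, and it is weakly dense in $M$. The identity $y=n\sum_ip_iE(p_iy)$ holds on it, and therefore on $M$. \fin

\section{The higher relative commutants}

We identify $N$ with $R$ through $\alpha$. Fix $k\geq1$. By Proposition \ref{basis}, the $k$-th relative tensor power of the $N$-$N$-bimodule $L^2(M)$ is $(\C^n)^{\otimes k}\otimes L^2(R)$. The right action is the obvious one, and $x\in R$ acts on the left by the matrix with entries
\[
\alpha^{(k)}(x)_{(i_1\dots i_k),(j_1\dots j_k)}=\alpha_{i_kj_k}\circ\dots\circ\alpha_{i_1j_1}(x).
\]
For $U\in M_n(R)$ let $U^{[j]}$ denote $U$ acting on the $j$-th copy of $\C^n$, and put $U^{(k)}=U^{[k]}\cdots U^{[1]}$. Iterating (\ref{alpha}) gives
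\begin{equation}\label{alphak}
\alpha^{(k)}(x)=U_m^{(k)}(1\otimes x)U_m^{(k)*}\qquad(x\in R_{m-k}).
\end{equation}
We have to determine the {\it central} vectors $\eta$, those with $\alpha^{(k)}(x)\eta=\eta x$ for all $x\in R$.

We need some facts on the quantum permutation group $S_n^+$, whose function algebra is generated by the entries of a universal $n\times n$ magic unitary \cite{Wa}. A family of closed quantum subgroups {\it generates} a quantum group if, in every tensor power of $\C^n$, their common fixed vectors are exactly its fixed vectors.
\begin{itemize}
\item[(Q1)] The space ${\rm NC}_k\subset(\C^n)^{\otimes k}$ of fixed vectors of $S_n^+$ is spanned by the vectors attached to non-crossing partitions. For $n\geq4$ its dimension is the Catalan number $\frac1{k+1}\binom{2k}k$, see \cite{Ba99}. Thus $U^{(k)}(c\otimes1)=c\otimes1$ for $c\in{\rm NC}_k$ and every magic unitary $U$.
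\item[(Q2)] There is no closed quantum subgroup strictly between ${\rm Sym}(5)$ and $S_5^+$. This is due to T.~Banica \cite{Ba21} and rests on the classification of subfactors of index $5$.
\item[(Q3)] For $n\geq6$, $S_n^+$ is generated by ${\rm Sym}(n)$ and $S_{n-1}^+$, see \cite{BCF}.
\end{itemize}

Let $A$ be a pair and $B$ a triple disjoint from it. Denote the projections in (\ref{gate}) for $A$ by $Q_a$ and those for $B$ by $Q_b,Q_{b^2}$. Put $Q_1=1-Q_a-Q_b-Q_{b^2}$. Then $\sum_\theta Q_\theta\otimes\theta$, with $\theta\in\{1,a,b,b^2\}$, is a magic unitary over the group algebra of $\Gamma=\langle a,b:a^2=b^3=1\rangle$. It exhibits the dual of $\Gamma$ as a quantum subgroup of $S_n^+$. For $w\in\Gamma$ set
\[
Q^{(k)}_w=\sum_{\theta_k\cdots\theta_1=w}Q_{\theta_1}\otimes\dots\otimes Q_{\theta_k}.
\]
The fixed vectors of this subgroup form the range ${\rm Fix}_k(A,B)$ of $Q_1^{(k)}$.

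The quantum group generated by these subgroups contains all transpositions. The subgroups with $A\cup B=\{1,\dots,5\}$ generate a non-classical quantum group containing ${\rm Sym}(5)$, which is $S_5^+$ by (Q2). Induction with (Q3) now gives
\begin{equation}\label{gen}
\bigcap_{A,B}{\rm Fix}_k(A,B)={\rm NC}_k .
\end{equation}

Let $\eta$ be a central vector. Let $F_m:R\to R_m$ be the trace preserving expectation, applied entrywise to vectors. For $m\geq k$ put
\[
\eta_m=U_m^{(k)*}\eta,\qquad\varepsilon_m=\|\eta-F_m\eta\|_2=\|\eta_m-F_m\eta_m\|_2 .
\]
Then $\varepsilon_m\to0$. By (\ref{alphak}), the entries of $\eta_m$ commute with $R_{m-k}$.

\begin{lemma}\label{local}
Let $k\leq m\leq m'$, and put $W_l=G_{m-k+1}\cdots G_l$. Then
\[
\eta_{m'}=W_{m'}^{(k)*}\,W_m^{(k)}\,\eta_m .
\]
\end{lemma}

\pf We have $U_{m'}^{(k)*}U_m^{(k)}=Z_k$, where $Z_0=1$ and
\[
Z_{j+1}=(U_{m'}^{[k-j]})^*\,Z_j\,U_m^{[k-j]}\qquad(0\leq j<k).
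\]
Assume that $Z_j$ acts on the last $j$ copies of $\C^n$ and has entries in the algebra generated by the $s_l$ with $l\geq m-j+2$. Then $Z_j$ commutes with $G_l^{[k-j]}$ for $l\leq m-j$, so these factors cancel in $Z_{j+1}$. This proves the assumption for $j+1$. In particular, the factors $G_1,\dots,G_{m-k}$ cancel at every step. \fin

\begin{lemma}\label{run}
Suppose that $S_{m-k+1},\dots,S_{m+2k+1}$ alternate between a pair $A$ and a triple $B$. Then $\|\eta_m-c\otimes1\|_2\leq2\varepsilon_m$ for some $c\in{\rm Fix}_k(A,B)$.
\end{lemma}

\pf Put $m'=m+2k+1$. For $l\in\{m,m'\}$ let $\pi_l(a)$ be the product of the $s_t$ with $m-k<t\leq l$ and $S_t=A$. Define $\pi_l(b)$ in the same way with $B$. The factors in each product commute, so we obtain homomorphisms $\pi_l$ from $\Gamma$ to the unitary group of $R_l$. Since $A\cap B=\emptyset$, formula (\ref{gate}) gives
\[
W_l=\sum_\theta Q_\theta\otimes\pi_l(\theta),\qquad W_l^{(k)}=\sum_wQ_w^{(k)}\otimes\pi_l(w).
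\]
Only words $w$ with at most $k$ syllables occur. Put
\[
y_w=(Q_w^{(k)}\otimes\pi_m(w))\,\eta_m,\qquad\delta_w=\|y_w-F_my_w\|_2 .
\]
Then $\sum_w\delta_w^2=\varepsilon_m^2$. By Lemma \ref{local}, $\pi_{m'}(w)^*y_w=Q_w^{(k)}\eta_{m'}$, so the entries of this vector commute with $R_{m+k+1}$.

For $w=1$ it follows that the entries of $F_my_1$ lie in the center of the factor $R_m$. Hence $F_my_1=c\otimes1$ with $c\in{\rm Fix}_k(A,B)$.

Let $w\neq1$ and choose $v\in T_{m+k+1}$. Every vertex at a level between $m+1$ and $m+2k$ lies in one $2$-cycle of $\pi_{m'}(a)$ and one $3$-cycle of $\pi_{m'}(b)$. The graph in which two cycles are adjacent when they share a vertex has no circuits. A reduced word with at most $k$ syllables moves $v$ through consecutive distinct cycles without backtracking. Therefore $v'=\pi_{m'}(w)v$ differs from $v$, and its level is greater than $m$.

Let $x$ be a self-adjoint unitary of trace zero in the tensor factor at $v$, and let $x'=\pi_{m'}(w)x\pi_{m'}(w)^*$ be its copy at $v'$. The commutation relation above says that $y_w=x'y_wx$. Both $x$ and $x'$ commute with $R_m$, and $\tau(x'x)=0$. So
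\[
F_my_w=F_m\big(x'(y_w-F_my_w)x\big),
\]
and $\|F_my_w\|_2\leq\delta_w$. Summing over $w$ gives $\|\eta_m-c\otimes1\|_2^2\leq2\varepsilon_m^2$. \fin

\begin{lemma}\label{compare}
For every $L$ there is a constant $C=C(k,L)$ such that, for all sufficiently large $m$, all $m'$ with $m\leq m'\leq m+L$, and all $c,c'\in(\C^n)^{\otimes k}$,
\[
\|c-c'\|\leq C\big(\|\eta_m-c\otimes1\|_2+\|\eta_{m'}-c'\otimes1\|_2\big).
\]
\end{lemma}

\pf By Lemma \ref{local}, $\eta_{m'}=Z\eta_m$, where $Z$ is a product of at most $q=k(2k+L)$ unitaries $(G_l^{[j]})^{\pm1}$ with $l>m-k$. By (\ref{gate}), each of them is a sum of at most three terms (scalar matrix)$\,\otimes\,$(permutation), and the scalar matrices add up to $1$. Hence
\[
Z=\sum_{g\in\Sigma}Z_g\otimes g,\qquad\sum_{g\in\Sigma}Z_g=1,
\]
where $\Sigma$ is a set of at most $3^q$ permutations containing the identity.

The group generated by the $s_l$ with $l>m-k$ acts in the same way on each of the $|T_{m-k}|$ disjoint subtrees rooted at level $m-k$. A non-trivial element $g$ of this group therefore has at least $|T_{m-k}|$ non-trivial cycles, and $0\leq\tau(g)\leq2^{-|T_{m-k}|}$. For large $m$ the Gram matrix of $\Sigma$ in $L^2(R)$ is thus at least $1/2$. Consequently,
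\[
\|c-c'\|^2=\Big\|\sum_{g\in\Sigma}(Z_gc-\delta_{g,1}c')\Big\|^2\leq2\cdot3^q\,\|Z(c\otimes1)-c'\otimes1\|_2^2 .
\]
The assertion follows because $Z$ is unitary. \fin

\begin{proposition}\label{TL}
$N\subset M$ is a hyperfinite $A_\infty$-subfactor of index $n$.
\end{proposition}

\pf Let $\eta$ be central, and consider a late occurrence of the block given by (S3). For each couple $(A,B)$, Lemma \ref{run} yields a position $m$ in this block and a vector $c_{A,B}\in{\rm Fix}_k(A,B)$ with $\|\eta_m-c_{A,B}\otimes1\|_2\leq2\varepsilon_m$. The block has a fixed length. So by Lemma \ref{compare} the mutual distances of the vectors $c_{A,B}$ tend to zero as the occurrence moves to infinity.

Along a subsequence these vectors converge to one vector $c$, and $c\in{\rm NC}_k$ by (\ref{gen}). By (Q1),
\[
\|\eta-c\otimes1\|_2=\|U_m^{(k)}(\eta_m-c\otimes1)\|_2\longrightarrow0 .
\]
Thus every central vector lies in ${\rm NC}_k\otimes1$.

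For $k=1$ this shows that $N'\cap M=\C$. So $M$ is a ${\rm II}_1$ factor, and $[M:N]=n$ by Proposition \ref{basis}. It is hyperfinite, being a subfactor of $M_n(R)$ \cite{Co}.

Let $N\subset M=M_0\subset M_1\subset\cdots$ be the Jones tower. The $k$-th relative tensor power of $L^2(M)$ is $L^2(M_{k-1})$. Hence $\dim(N'\cap M_{k-1})\leq\frac1{k+1}\binom{2k}k$. The $k-1$ Jones projections in this algebra already generate a unital subalgebra of that dimension \cite{Jo83}. \fin

\section{The absence of hypertraces}

For $m\geq0$ let $K_m=L^2(R_m)\ominus L^2(R_{m-1})$, and let $P_m$ be the projection of $L^2(R)$ onto $K_m$. There are two unitaries from $\C^n\otimes L^2(R)$ onto $L^2(M)$:
\[
\Lambda(e_i\otimes y)=\sqrt n\,p_i\alpha(y),\qquad\Lambda'(e_j\otimes x)=\sqrt n\,\alpha(x)p_j .
\]
By (\ref{comm}), $V=\Lambda^*\Lambda'$ is the operator matrix $(\alpha_{ij})$. For an operator matrix $X=(X_{ij})$ on $\C^n\otimes L^2(R)$ we write $\Tr X=\sum_iX_{ii}$.

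The next lemma says that a vector in $K_m$ has $d_{m+1}-1$ ways of going up one level, while a vector in $K_{m+1}$ can have come up in at most one way.

\begin{lemma}\label{flow}
There are mutually orthogonal projections $I_m$, $m\geq0$, on $\C^n\otimes L^2(R)$ with
\[
\Tr I_m=(d_{m+1}-1)P_m,\qquad\Tr(VI_mV^*)\leq P_{m+1}.
\]
\end{lemma}

\pf Fix $m$ and write $U_{m-1}=(u_{ij})$. Let $U_{\rm l}$ and $U_{\rm r}$ be the matrices whose $(i,j)$-entries are left and right multiplication by $u_{ij}$ on $L^2(R)$. They are magic unitaries. They preserve $\C^n\otimes K_m$, since $K_m$ is an $R_{m-1}$-bimodule.

By (S1) and (\ref{gate}),
\[
G_mG_{m+1}=\sum_\theta Q_\theta\otimes g_\theta ,
\]
where the $Q_\theta$ are mutually orthogonal projections with sum $1$. The terms are the $Q_{m,j}\otimes s_m^j$, the $Q_{m+1,j}\otimes s_{m+1}^j$, and one term with $g_\theta=1$. Define the unitary $Y=\sum_\theta Q_\theta\otimes{\rm Ad}\,g_\theta$ on $\C^n\otimes L^2(R)$. For $x\in K_m$, formula (\ref{alpha}) with $U_{m+1}=U_{m-1}G_mG_{m+1}$ gives
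\[
\alpha_{ij}(x)=\sum_{a,b}u_{ia}\,Y_{ab}(x)\,u_{jb}.
\]
If $(Q_\theta)_{ab}\neq0$, then $u_{jb}$ commutes with $g_\theta$. For powers of $s_{m+1}$ this holds because $u_{jb}\in R_{m-1}$. For non-trivial powers of $s_m$ we have $b\in S_m$, and Lemma \ref{magic} applies. So $Y_{ab}(x)u_{jb}=Y_{ab}(xu_{jb})$, that is,
\begin{equation}\label{factor}
V=U_{\rm l}\,Y\,U_{\rm r}^*\quad\mbox{on }\C^n\otimes K_m .
\end{equation}

For $1\leq j\leq d_{m+1}-1$ let $P_{m,j}$ be the projection onto $s_{m+1}^jK_ms_{m+1}^{-j}$. This space is the tensor product of $L^2(R_{m-1})$ with the trace zero part of the algebra sitting on $T_m\times\{j\}\subset T_{m+1}$. For different $j$ these spaces are mutually orthogonal $R_{m-1}$-sub-bimodules of $K_{m+1}$. Put
\[
I_m=U_{\rm r}\Big(\sum_jQ_{m+1,j}\otimes P_m\Big)U_{\rm r}^*\;\leq\;1\otimes P_m .
\]
By (\ref{factor}),
\[
VI_mV^*=U_{\rm l}\Big(\sum_jQ_{m+1,j}\otimes P_{m,j}\Big)U_{\rm l}^* .
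\]
If $X$ is a magic unitary whose entries commute with an operator $P$, and $Q\in M_n(\C)$, then
\[
\Tr\big(X(Q\otimes P)X^*\big)=\sum_{i,a,b}Q_{ab}X_{ia}X_{ib}P=\Big(\sum_aQ_{aa}\Big)P .
\]
Each $Q_{m+1,j}$ has rank one. Hence $\Tr I_m=(d_{m+1}-1)P_m$ and $\Tr(VI_mV^*)=\sum_jP_{m,j}\leq P_{m+1}$. \fin

Consider the projection
\[
f=\sum_{i=1}^np_i\otimes p_i^\op\in M\bar\otimes M^\op,\qquad(E\otimes E)(f)=\frac1n .
\]

\begin{proposition}\label{gap}
Let $\zeta\in L^2(N)\otimes L^2(N^\op)$ be a unit vector, and let $\zeta_0$ be its projection onto $\C1\otimes L^2(N^\op)$. Then
\[
\|\zeta-\zeta_0\|_2^2\leq12\,n^{3/2}\,\|f\zeta-\zeta f\|_2 .
\]
\end{proposition}

\pf Put $\mu_m=\|(P_m\otimes1)\zeta\|_2^2$ and $\mu=\sum_{m\geq0}\mu_m=\|\zeta-\zeta_0\|_2^2$. The vectors $\sqrt n\,f\zeta$ and $\sqrt n\,\zeta f$ have norm one. Let $\gamma$ be their distance. Consider the mutually orthogonal projections
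\[
\Pi_m=\Lambda'I_m\Lambda'^*\otimes1=\Lambda(VI_mV^*)\Lambda^*\otimes1
\]
on $L^2(M)\otimes L^2(M^\op)$.

Left multiplications by $\sqrt n\,p_i^\op$, $1\leq i\leq n$, are isometries from $L^2(N^\op)$ to $L^2(M^\op)$ with orthogonal ranges. The same holds for right multiplications. So the terms with different $i$ in $\Pi_m(f\zeta)$, and those in $\Pi_m(\zeta f)$, are orthogonal. Lemma \ref{flow} gives
\begin{align*}
\|\Pi_m(\sqrt n\,\zeta f)\|_2^2&=\tfrac1n\big\langle(\Tr I_m\otimes1)\zeta,\zeta\big\rangle=\tfrac1n(d_{m+1}-1)\mu_m,\\
\|\Pi_m(\sqrt n\,f\zeta)\|_2^2&=\tfrac1n\big\langle(\Tr(VI_mV^*)\otimes1)\zeta,\zeta\big\rangle\leq\tfrac1n\mu_{m+1}.
\end{align*}
By the Cauchy--Schwarz inequality, the absolute differences of the left hand sides sum to at most $2\gamma$. Hence there are numbers $r_m\geq0$ with
\[
\mu_{m+1}\geq(d_{m+1}-1)\mu_m-r_m,\qquad\sum_mr_m\leq2n\gamma .
\]
By (S2) this implies
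\[
\mu_{m+3}\geq2\mu_m-2(r_m+r_{m+1}+r_{m+2}).
\]
Summing over $m$ yields $\mu\geq2\mu-12n\gamma$, which is the assertion. \fin

\noindent{\it Proof of Theorem \ref{main}:}
By Proposition \ref{TL} only (\ref{ineq}) remains to be shown. Let $\omega$ be a compatible normal state. The mapping $nE-\id$ is completely positive, so
\[
\omega\;\leq\;n\,\omega\circ(\id\otimes E)\;=\;n\,\omega\circ(E\otimes E).
\]
Write the densities of $\omega$ and $\omega\circ(E\otimes E)$ with respect to the trace as $\xi^2$ and $\zeta^2$. Here $\xi\in L^2(M\bar\otimes M^\op)$ and $\zeta\in L^2(N\bar\otimes N^\op)$ are positive unit vectors.

We have $\xi^2\leq n\zeta^2$. Operator monotonicity of the square root gives $\xi\leq\sqrt n\,\zeta$, and therefore $\sqrt n\,\langle\zeta,\xi\rangle\geq1$. Put
\[
\varepsilon=(1-\omega(f))^{1/2}=\|\xi-f\xi\|_2 .
\]
Then ${\rm Re}\,\langle\sqrt n\,f\zeta,\xi\rangle\geq1-\sqrt n\,\varepsilon$. Both vectors have norm one, so
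\[
\|\xi-\sqrt n\,f\zeta\|_2^2\leq2\sqrt n\,\varepsilon .
\]
Taking adjoints gives the same estimate for $\sqrt n\,\zeta f$. Proposition \ref{gap} now yields
\[
\|\zeta-\zeta_0\|_2^2\leq24\,n\,(2\sqrt n\,\varepsilon)^{1/2}\leq36\,n^2\varepsilon^{1/2}.
\]
Let $u\in N$ be a unitary of trace zero and $X=u\otimes(u^*)^\op$. Then $\langle X\zeta_0,\zeta_0\rangle=0$, and so
\[
|\omega(X)|=|\langle X\zeta,\zeta\rangle|\leq2\|\zeta-\zeta_0\|_2\leq12\,n\,\varepsilon^{1/4}.
\]
This is (\ref{ineq}). \fin

\noindent{\it Proof of Corollary \ref{cor}:}
In each case we produce compatible normal states which converge to $x\otimes y^\op\mapsto\tau(xy)$ on elementary tensors. This contradicts (\ref{ineq}), whose left hand side would tend to $1$ and whose right hand side would tend to $0$.

(i) Suppose that $\varphi=\varphi\circ{\cal E}$ is a state with $M$ in its centralizer. Normal states are weak*-dense, and ${\cal E}$ is normal. So $\varphi$ lies in the weak*-closure of the convex set of normal ${\cal E}$-invariant states. Day's convexity argument gives a net $(\psi_\iota)$ in this set with $\|\psi_\iota\circ{\rm Ad}\,v-\psi_\iota\|\to0$ for every unitary $v\in M$.

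Let $\xi_\iota=\psi_\iota^{1/2}$ in the standard form $L^2({\cal M})$. By the Powers--St{\o}rmer inequality, $\|x\xi_\iota-\xi_\iota x\|\to0$ for $x\in M$. Define
\[
\omega_\iota(x\otimes y^\op)=\langle x\xi_\iota y,\xi_\iota\rangle .
\]
Every weak*-cluster point of $(\psi_\iota|_M)$ is a tracial state, hence equals $\tau$. So $\omega_\iota(x\otimes y^\op)\to\tau(xy)$.

Write ${\cal M}=\bigoplus_jB(H_j)$. Then $L^2({\cal M})=\bigoplus_jH_j\otimes\overline{H_j}$, and $M$ acts normally on each $H_j$. Therefore $\omega_\iota$ is a normal state on $M\bar\otimes M^\op$.

Finally, ${\cal E}$ induces an isometric ${\cal N}$-bimodule embedding $L^2({\cal N})\subset L^2({\cal M})$, given by $\psi^{1/2}\mapsto(\psi\circ{\cal E})^{1/2}$. The compression to $L^2({\cal N})$ of left multiplication by $x\in{\cal M}$ is left multiplication by ${\cal E}(x)$. For $y\in N$ both $\xi_\iota$ and $\xi_\iota y$ lie in $L^2({\cal N})$. Hence $\omega_\iota$ is compatible.

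(ii) For a map $\Phi$ as in the statement, consider the functional $x\otimes y^\op\mapsto\tau(x\Phi(y))$. It is positive because $\Phi$ is completely positive. It is a finite sum of products of normal functionals, so it is normal. For $y\in N$ we have $\tau(x\Phi(y))=\tau(E(x)\Phi(y))$. Dividing by $\tau(\Phi(1))$, which tends to $1$, gives the required states.

If a finite-dimensional subalgebra $P\subset M$ forms a commuting square with $N$, then the trace preserving expectation onto $P$ maps $N$ into $N$. This gives the last assertion. \fin

\section{Further results}

The spectral gap also excludes central sequences.

\begin{proposition}
Let $N\subset M$ be the subfactor constructed above, and let ${\cal U}$ be a free ultrafilter on the positive integers. Then
\[
\{p_1,\dots,p_n\}'\cap N^{\cal U}=\C .
\]
The inclusions $N\subset M$ and $N\bar\otimes R\subset M\bar\otimes R$ are non-isomorphic hyperfinite $A_\infty$-subfactors of index $n$, and neither is weakly amenable.
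\end{proposition}

\pf Let $x\in N$ with $\tau(x)=0$ and $\|x\|_2=1$. Proposition \ref{gap} for $\zeta=x\otimes1$ gives
\[
1\leq12\,n^{3/2}\sum_i\|p_ix-xp_i\|_2 .
\]
This proves the first assertion, and hence $M'\cap N^{\cal U}=\C$. The second inclusion has the same standard invariant, but it has non-trivial central sequences in $1\otimes R$. Every W*-representation of it satisfies the hypotheses of Corollary \ref{cor}(i) for $N\otimes1\subset M\otimes1$. \fin

\begin{corollary}
For an integer $n\geq4$, a hyperfinite $A_\infty$-subfactor of index $n$ which is not weakly amenable exists if and only if $n\geq5$.
\end{corollary}

\pf The graph $A_\infty$ has norm $2$. So a hyperfinite $A_\infty$-subfactor of index $4$ is amenable, and hence weakly amenable \cite{Po94,Po23}. For $n\geq5$ apply Corollary \ref{cor}. \fin

The threshold is visible in the construction. The tree branches only at triples, and a triple needs a disjoint pair as its neighbour. The method therefore gives no examples between $4$ and $5$. A proof of weak amenability in that range would have to use the smallness of the index, since hyperfiniteness and the principal graph $A_\infty$ do not suffice.

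\begin{thebibliography}{99}

\bibitem{Ba99} T.~Banica, Symmetries of a generic coaction, {\it Math. Ann.} {\bf 314} (1999), 763--780.

\bibitem{Ba21} T.~Banica, Homogeneous quantum groups and their easiness level, {\it Kyoto J. Math.} {\bf 61} (2021), 171--205.

\bibitem{BC} D.~Bisch, J.~C\'aceres, New hyperfinite subfactors with infinite depth, preprint, 2025.

\bibitem{BCF} M.~Brannan, A.~Chirvasitu, A.~Freslon, Topological generation and matrix models for quantum reflection groups, {\it Adv. Math.} {\bf 363} (2020), 106982.

\bibitem{Co} A.~Connes, Classification of injective factors, {\it Ann. of Math.} {\bf 104} (1976), 73--115.

\bibitem{FK} M.~Frank, E.~Kirchberg, On conditional expectations of finite index, {\it J. Operator Theory} {\bf 40} (1998), 87--111.

\bibitem{Jo83} V.~F.~R.~Jones, Index for subfactors, {\it Invent. Math.} {\bf 72} (1983), 1--25.

\bibitem{Jo83b} V.~F.~R.~Jones, A converse to Ocneanu's theorem, {\it J. Operator Theory} {\bf 10} (1983), 61--63.

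\bibitem{Kit} K.~Kitamura, Classifiable C*-algebras have quantum symmetries, arXiv:2609.16999.

\bibitem{OP} N.~Ozawa, S.~Popa, On a class of ${\rm II}_1$ factors with at most one Cartan subalgebra, {\it Ann. of Math.} {\bf 172} (2010), 713--749.

\bibitem{PP} M.~Pimsner, S.~Popa, Entropy and index for subfactors, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 19} (1986), 57--106.

\bibitem{Po94} S.~Popa, Classification of amenable subfactors of type II, {\it Acta Math.} {\bf 172} (1994), 163--255.

\bibitem{Po23} S.~Popa, W*-representations of subfactors and restrictions on the Jones index, {\it Enseign. Math.} {\bf 69} (2023), 149--215; arXiv:2112.15148.

\bibitem{Sch} J.~K.~Schou, {\it Commuting squares and index for subfactors}, Ph.D. thesis, 1990; arXiv:1304.5907.

\bibitem{Va} S.~Vaes, Strictly outer actions of groups and quantum groups, {\it J. Reine Angew. Math.} {\bf 578} (2005), 147--184.

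\bibitem{Wa} S.~Wang, Quantum symmetry groups of finite spaces, {\it Comm. Math. Phys.} {\bf 195} (1998), 195--211.

\end{thebibliography}

\end{document}
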